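\documentclass[aps,12pt,final,notitlepage,oneside,onecolumn,nobibnotes,nofootinbib,noshowpacs,centertags]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\lk}{\mathrm{lk}}

\begin{document}

\title{LIPSCHITZ HOMOTOPY GROUPS OF THE HEISENBERG GROUPS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homotopy invariant of Lipschitz maps into the Heisenberg group $\HH^n$ is constructed. Its values lie in the homotopy groups of a wedge of Postnikov sections of $S^n$. It follows that for $n=2,3$ the group $\pi_k^{\Lip}(\HH^n)$ is nontrivial exactly when $k\ge n$, and that for $n\ge4$ it is nontrivial for all $k\ge 2n-1$, with at most three exceptions. Nontrivial H\"older homotopy groups are found in infinitely many degrees for all exponents above $(n+1)/(n+2)$.
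\end{abstract}
\maketitle

Let $\HH^n$ be the Heisenberg group, i.e., $\R^{2n+1}$ with the contact form $\theta=dz-y\cdot dx$ and the Carnot--Carath\'eodory distance $d_c$. The \emph{Lipschitz homotopy group} $\pi_k^{\Lip}(\HH^n)$ is defined like the usual one, all maps and homotopies being Lipschitz with respect to $d_c$. In the same way $\gamma$--H\"older maps give groups $\pi_k^\gamma(\HH^n)$.

The problem of deciding which of the groups $\pi_k^{\Lip}(\HH^n)$ are nontrivial goes back to \cite{DHLT}. For each $n\ge2$ nontriviality has been known in at most three degrees $k$. Below the problem is solved for $\HH^2$ and $\HH^3$, and for each $n\ge4$ in all but finitely many degrees (Theorem \ref{main}). The degrees left undecided are among $n+2,\dots,2n-2$ and $2n+1$, $2n+4$, $2n+8$.

Di Pietro and Vinogradov \cite{DV} filter differential forms by the ideal of those that vanish on Lagrangian, or Legendre, submanifolds. The quotient by this ideal, which is the column $E_0^{0,*}$ of their spectral sequence, ends in degree $n$. So any $n$--form defines a class in $E_1^{0,n}$, and its integral over an $n$--cycle is preserved by homotopies that annihilate the ideal. Lipschitz homotopies do so. The linking number with a Legendre sphere is a singular functional of this kind. A well known rank bound (Proposition \ref{rank}), which expresses the same vanishing, helps us to lift it from a cohomology class to a map into a Postnikov section of $S^n$. Several spheres then give a map into a wedge of such sections, and these wedges have homotopy in almost all degrees.

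\section{Notations and preliminaries}

We assume $n\ge2$ and write $\HH=\HH^n$. The group law is
$$(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+y\cdot x'),$$
and the unit $o$ is the base point. The distance $d_c$ is left invariant and complete, and the dilation $\delta_t(x,y,z)=(tx,ty,t^2z)$ multiplies it by $t$. On bounded sets
$$C^{-1}|p-p'|\le d_c(p,p')\le C|p-p'|^{1/2}.$$
The Lebesgue measure $\mu$ is invariant under translations and inversion, and a ball of radius $r$ has measure $cr^{2n+2}$. Two further facts will be used.
\begin{itemize}
\item[(A)] A Lipschitz map $f$ from an open subset of $\R^\nu$ to $\HH$ has at almost every point $x$ a differential in the sense of \cite{Pan}. This is a homomorphism $D\colon\R^\nu\to\HH$ commuting with dilations and such that $d_c(f(x+v),f(x)D(v))=o(|v|)$.
\item[(B)] For $1\le i\le n$, any $\lambda$--Lipschitz map $\partial[0,1]^i\to\HH$ has a $C\lambda$--Lipschitz extension to $[0,1]^i$, with $C=C(n)$ (see \cite{WY1}).
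\end{itemize}

The \emph{contact ideal} $\mathcal I$ is generated by $\theta$ and $d\theta$. By the Hodge--Lepage expansion it contains all forms of degree greater than $n$ (see \cite{DV,Rum}). This has the following well known consequence.

\begin{proposition}\label{rank}
For $f$ as in {\rm(A)}, almost everywhere $f^*\mathcal I=0$ and the image of $D$ is a horizontal subgroup of dimension at most $n$.
\end{proposition}

\begin{proof}
Lipschitz curves are horizontal, so $f^*\theta=0$. Then $f^*d\theta=d(f^*\theta)=0$ in the sense of distributions. Hence $f^*$ annihilates all $(n+1)$--forms, and $df$ has rank at most $n$. The homomorphism $D$ is horizontal and has the same $(x,y)$--components as $df$.
\end{proof}

Two cases are treated simultaneously:
$$\gamma=1,\quad q=n+2;\qquad\qquad \frac{n+1}{n+2}<\gamma<1,\quad q=n+1 .$$
Let $P$ be obtained from $S^n$ by attaching cells of dimension greater than $q$ so that $\pi_i(P)=0$ for $i\ge q$. In the second case $P=K(\Z,n)$. The base point is $e=(0,\dots,0,1)\in S^n\subset\R^{n+1}$, and
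$$W=P\vee\dots\vee P\qquad(m\text{ summands}).$$
Polyhedra are compact and carry a fixed triangulation. A subpolyhedron is a subcomplex of some subdivision.

\section{The singular set}

\begin{definition}
A closed subset $Z$ of a polyhedron $Y$ is \emph{thin} if for each simplex $\sigma$ the Hausdorff measure $\mathcal H^{\dim\sigma-q}(Z\cap\sigma)$ is zero. For $\dim\sigma\le q$ this means that $Z\cap\sigma=\emptyset$.
\end{definition}

\begin{proposition}\label{thin}
Let $L\subset\HH$ be a compact Legendre submanifold and $f\colon Y\to\HH$ a $\gamma$--H\"older map. Then $Z_g=f^{-1}(gL)$ is thin for almost all $g\in\HH$.
\end{proposition}

\begin{proof}
The translate $gL$ meets a set $X$ iff $g\in XL^{-1}$. If $X$ is a ball of radius $r\le1$, then $\mu(XL^{-1})=\mu(LX^{-1})$ equals the measure of the $r$--neighborhood of $L$. Since $L$ is covered by $Cr^{-n}$ balls of radius $r$,
\begin{equation}\label{tube}
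\mu(XL^{-1})\le Cr^{n+2}.
\end{equation}

Fix a simplex $\sigma$ of dimension $\nu$. For $x\in\sigma$ let $X_{x,\varepsilon}$ be the image under $f$ of the $\varepsilon$--ball in $\sigma$ about $x$. We claim that
\begin{equation}\label{small}
\int_\sigma\mu(X_{x,\varepsilon}L^{-1})\,dx=o(\varepsilon^q).
\end{equation}
For $\gamma<1$ this follows from (\ref{tube}), because $\gamma(n+2)>q$. For $\gamma=1$ the integrand is at most $C\varepsilon^{n+2}$. Moreover, by (A) and Proposition \ref{rank}, for almost every $x$, every $t\in(0,1)$ and all small $\varepsilon$, the set $X_{x,\varepsilon}$ is covered by $Ct^{-n}$ balls of radius $t\varepsilon$. The integrand is then at most $Ct^2\varepsilon^{n+2}$, and (\ref{small}) follows by dominated convergence.

Let $v_\varepsilon(g)$ be the volume of the $\varepsilon$--neighborhood of $Z_g\cap\sigma$ in $\sigma$. By Fubini's theorem the left hand side of (\ref{small}) is $\int v_\varepsilon\,d\mu$. By Fatou's lemma, $\liminf\varepsilon^{-q}v_\varepsilon(g)=0$ for almost all $g$. It remains to note that $Z_g\cap\sigma$ is covered by at most $C\varepsilon^{-\nu}v_\varepsilon(g)$ balls of radius $2\varepsilon$.
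\end{proof}

Thin sets are removable, up to homotopy, for maps into $P$.

\begin{proposition}\label{remove}
Let $Z\subset Y$ be thin and let $Y_1\subset Y\setminus Z$ be a subpolyhedron. Then restriction is a bijection of the sets of homotopy classes
$$[Y,Y_1;P,e]\longrightarrow[Y\setminus Z,Y_1;P,e].$$
\end{proposition}

\begin{proof}
We show that the pair $(Y,Y\setminus Z)$ is $q$--connected. A map $(D^i,\partial D^i)\to(Y,Y\setminus Z)$, $i\le q$, can be approximated by one that sends each simplex of a triangulation of $D^i$ affinely into a simplex of $Y$. Let the image of each vertex vary in the open simplex containing it, and let $\Pi$ be the manifold of these parameters.

For an open simplex $\tau$ of $D^i$ the evaluation map is a submersion from $\Pi\times\tau$ to an open simplex of $Y$. So the preimage of $Z$ has zero Hausdorff measure in dimension $\dim\Pi+\dim\tau-q\le\dim\Pi$, and its projection to $\Pi$ is a null set. Thus an arbitrarily small perturbation moves $D^i$ off $Z$.

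Consequently, up to homotopy equivalence relative to $Y_1$, the space $Y$ is obtained from $Y\setminus Z$ by attaching cells of dimension greater than $q$. Maps into $P$ and their homotopies extend over such cells.
\end{proof}

\section{The linking class}

\begin{definition}
A \emph{gauge} is a continuous map $\Phi\colon\HH\to\R^{n+1}$ that equals $e$ outside a compact set $B$, called its \emph{support}, and whose zero set is a compact Legendre submanifold $L$.
\end{definition}

\begin{example}\label{ex}
The zero set of
$$\Phi^0(x,y,z)=\big(y+3z^{1/3}x,\ |x|^2+z^{2/3}-1\big)$$
is the Legendre sphere $L=\{(u,-3tu,t^3)\ |\ (u,t)\in S^n\subset\R^n\times\R\}$. The set where $\Phi^0$ is a nonpositive multiple of $e$ is compact. Take a compactly supported function $0\le\psi\le1$ equal to $1$ near this set. Then $\Phi=\psi\Phi^0+(1-\psi)e$ is a gauge, and the linear homotopy from $\Phi$ to $\Phi^0$ has no zeros outside $L$.

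Consider the Legendre sphere $\alpha(u,t)=(u,-3tu,t^3+1)$ and put $s=(t^3+1)^{1/3}>t$. Then $\Phi^0\alpha=(s-t)(3u,s+t)$. At $t=\pm1$ the number $s+t$ has the sign of $t$, so the linear homotopy from $\Phi^0\alpha$ to the identity of $S^n$ has no zeros. Thus $\Phi\alpha/|\Phi\alpha|$ has degree one.
\end{example}

Fix gauges $\Phi_1,\dots,\Phi_m$ with zero sets $L_j$ and pairwise disjoint supports $B_j\not\ni o$. Let $V$ be the neighborhood of $o$ formed by all $g$ with $o\notin\bigcup gB_j$. Let $Y_0\subset Y$ be a subpolyhedron, possibly empty, and let $f\colon(Y,Y_0)\to(\HH,o)$ be $\gamma$--H\"older. For $g\in V$ put
$$C_j=f^{-1}(gB_j),\qquad Z_j=f^{-1}(gL_j),\qquad
u_j=\frac{\Phi_j(g^{-1}f)}{|\Phi_j(g^{-1}f)|}\colon Y\setminus Z_j\to S^n\subset P .$$

\begin{definition}
A \emph{repair} of $f$ at $g$ consists of pairwise disjoint closed sets $K_j$, with $C_j\subset K_j\subset Y\setminus Y_0$, and maps $v_j\colon Y\to P$ such that on $Y\setminus Z_j$ the map $v_j$ is homotopic to $u_j$ through maps equal to $e$ outside $K_j$.
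\end{definition}

Since the $K_j$ are disjoint, $v=(v_1,\dots,v_m)$ maps $(Y,Y_0)$ to $(W,e)$, where $W$ is viewed as a subspace of $P^m$.

\begin{theorem}\label{link}
For almost all $g\in V$ a repair exists, and the class $\lk_g(f)=[v]\in[Y,Y_0;W,e]$ does not depend on its choice. If $\beta$ is a piecewise linear map of polyhedral pairs, then
\begin{equation}\label{nat}
\lk_g(f\beta)=\lk_g(f)\circ\beta\quad\text{for almost all }g.
\end{equation}
In particular, $\lk$ is a homomorphism from $\pi_k^\gamma(\HH)$ to the group of functions $V\to\pi_k(W)$ modulo equality almost everywhere.
\end{theorem}

\begin{proof}
By Proposition \ref{thin} we may assume that all $Z_j$ are thin. Take for $K_j$ small polyhedral neighborhoods of $C_j$. Proposition \ref{remove}, with $Y_1$ the closure of $Y\setminus K_j$, gives $v_j$.

Let $(K_j,v_j)$ and $(K'_j,v'_j)$ be two repairs. Construct a third one, $(K''_j,v''_j)$, with $K''_j$ so close to $C_j$ that it misses $K_i$ and $K'_i$ for $i\ne j$. The sets $K_j\cup K''_j$ have disjoint polyhedral neighborhoods that miss $Y_0$. By the injectivity in Proposition \ref{remove}, $v_j$ and $v''_j$ are homotopic through maps equal to $e$ outside the $j$--th neighborhood. So $v\simeq v''$, and similarly $v'\simeq v''$.

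The pullback by $\beta$ of a repair of $f$ is a repair of $f\beta$, whence (\ref{nat}). Homotopy invariance follows by applying (\ref{nat}) to the ends of $S^k\times[0,1]$. Additivity follows by applying it to the pinch map $S^k\to S^k\vee S^k$ and to the inclusions of the two summands.
\end{proof}

\section{Extension of spheres}

To realize values of $\lk$ we need Lipschitz maps into $\HH$ of complexes of large dimension. They are obtained by the self--similar construction of Kaufman \cite{Kau} and Wenger and Young \cite{WY2}. The case of one cell attached to $S^n$ is treated in \cite{WY2}. Here any finite number of cells is allowed.

Identify $S^n$ with $S=\partial[0,1]^{n+1}$ by a bi--Lipschitz map. For a positive integer $M$ cut $S$ into cubes of side $1/M$, and $[0,1]$ into $M^2$ equal intervals. Let $T$ be the $n$--skeleton of the product complex $S\times[0,1]$, each cell having the metric of a unit cube. Let $s_0\colon S\to T$ be the inclusion of the top $S\times\{1\}$. Let
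$$s_1,\dots,s_N\colon S\to T,\qquad N=2(n+1)M^{n+2}+1,$$
be the inclusions of the boundaries of the $(n+1)$--cells and of the bottom. Orient them so that $[s_0]=\sum_{i\ge1}[s_i]$ in $\pi_n(T)=H_n(T)$.

\begin{proposition}\label{subdiv}
For any $\lambda$--Lipschitz map $a\colon S\to\HH$ there is a map $b_a\colon T\to\HH$ with $b_as_0=a$ which is $C\lambda/M$--Lipschitz on each cell, and such that all maps $a_i=b_as_i$, $i\ge1$, are $C\lambda/M$--Lipschitz. The constant $C$ depends only on $n$.
\end{proposition}

\begin{proof}
After a translation and a dilation, $\lambda=1$ and $a(0)=o$. Put $b_a(v,t)=\delta_ta(v)$ on the top, on the bottom and at all vertices. On bounded sets $d_c(\delta_tp,\delta_{t'}p)\le C|t-t'|^{1/2}$, so images of adjacent vertices are at distance at most $C/M$. Extend $b_a$ successively over the remaining cells of dimensions $1,\dots,n$ by (B).
\end{proof}

\begin{theorem}\label{ext}
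Let $A_0$ be a finite complex obtained from $S^{n-1}$ by attaching cells of dimension at least $n+2$. Then the suspension $\Sigma A_0$ is homotopy equivalent, relative to $S$, to a polyhedron $Y$ such that every Lipschitz map $S\to\HH$ has a Lipschitz extension to $Y$.
\end{theorem}

\begin{proof}
Attach the cells of $\Sigma A_0$ one by one, by means of simplicial mapping cylinders. This gives polyhedra $S=Y^0\subset Y^1\subset\dots\subset Y$ such that
$$Y^l=X^l\cup Q,\qquad X^l\cap Q=\partial Q,\qquad Q=[0,1]^\nu,\qquad \nu=\nu(l)\ge n+3,$$
together with piecewise linear deformation retractions $r\colon X^l\to Y^{l-1}$. For a subpolyhedron $S\subset X\subset Y$, let $T[X]$ be $T$ with $N$ copies of $X$ glued along $s_1,\dots,s_N$.

Put $\ell=N^{-1/(n+3)}/8$, and fix $M$ so large that
\begin{equation}\label{scale}
C/M\le\ell,
\end{equation}
with $C$ from Proposition \ref{subdiv}. The cube of side $1/2$ concentric with $Q$ contains in its interior $N$ disjoint closed cubes $Q_i$ of side $\ell$. Let $R$ be the complement in $Q$ of their interiors.

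\emph{Step 1. There is a Lipschitz map $p\colon Y\to T[Y]$ with $p|_S=s_0$ and the following properties for each $l$. On $X^l$ one has $p=pr$; the cube $Q_i$ is mapped by a homothety onto the $i$--th copy of $Q$; and $p(R)\subset T[X^l]$.}

Start with the $N$--fold pinch map of the suspension. Compose it with the inclusions of the $N$ copies of $Y$, their base points being dragged along paths in $T$ to a common point. The result $p$ sends $Y^l$ to $T[Y^l]$, its restriction to $S$ is homotopic to $s_0$ in $T$, and it induces the diagonal map
$$\Z=H_\nu(Y^l,Y^{l-1})\to H_\nu(T[Y^l],T[Y^{l-1}])=\Z^N .$$
We deform $p$ by induction on $l$. Each deformation is extended to $Y$ so as to preserve the filtrations.

First make $p|_S=s_0$. If $p$ is already as required on $Y^{l-1}$, deform it on $X^l$ to $pr$. The space $R$ deformation retracts to the spheres $\partial Q_i$ joined by arcs, so some map $Q\to T[Y^l]$ has the required form. The pair $(T[Y^l],T[X^l])$ is $(\nu-1)$--connected and both spaces are simply connected. By the relative Hurewicz theorem, that map and $p|_Q$ represent the same element of $\pi_\nu(T[Y^l],T[X^l])$. Place the track of $\partial Q$ under a homotopy between them in a collar of $\partial Q$. We see that $p|_Q$ is homotopic relative to $\partial Q$ to a map of the required form. Finally, approximate $p|_R$ by a Lipschitz map relative to $\partial R$.

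\emph{Step 2.} By induction on $l$ we construct extensions $h_a\colon Y^l\to\HH$ of all Lipschitz maps $a\colon S\to\HH$ at once, so that
\begin{equation}\label{rec}
\Lip(h_a)\le\Lambda_l\,\Lip(a),\qquad h_a=\Big(b_a\cup\bigcup_i h_{a_i}\Big)\circ p .
\end{equation}
For $l=0$ put $h_a=a$. Given $h_a$ on $Y^{l-1}$, extend it to $X^l$ as $h_ar$. This preserves (\ref{rec}).

The second formula in (\ref{rec}) now defines $h_a$ on $R$. There $h_a$ is $\Lambda\,\Lip(a)$--Lipschitz, with $\Lambda$ independent of $a$. On $\partial Q$ it agrees with the map already defined, and on $\partial Q_i$ it is a rescaled copy of $h_{a_i}|_{\partial Q}$. Insert a rescaled copy of $h_{a_i}|_R$ in $Q_i$, and repeat this in the new holes. By (\ref{scale}), the Lipschitz constant on the pieces of the $t$--th generation is at most
$$\Lambda\,\big(C/(M\ell)\big)^t\,\Lip(a)\le\Lambda\,\Lip(a).$$
A segment crossing a cubical hole can be replaced by a path of comparable length in the boundary of the hole. Hence the map is uniformly Lipschitz on the union of all generations. This union is dense in $Q$, so the map extends to $Q$, and (\ref{rec}) holds on $Y^l$.
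\end{proof}

The inclusion $S^n\subset P$ extends to a map $\rho\colon\Sigma A_0\to P$, uniquely up to homotopy, because the other cells have dimension greater than $q$.

\begin{corollary}\label{real}
Suppose that for some $m$ the homomorphism
$$(\rho\vee\dots\vee\rho)_*\colon\pi_k(\Sigma A_0\vee\dots\vee\Sigma A_0)\to\pi_k(W)$$
is nonzero. Then $\pi_k^\gamma(\HH)$ is uncountable. If the image of this homomorphism contains an element of infinite order, then so does $\pi_k^\gamma(\HH)$.
\end{corollary}

\begin{proof}
Take $\Phi$ and $\alpha$ from Example \ref{ex}, and let $h\colon Y\to\HH$ be a Lipschitz extension of $\alpha$. Choose $g_1,\dots,g_m\in\HH$ so that the sets $g_j(B\cup h(Y))$ are pairwise disjoint and miss the $x_1$--axis. Put $\Phi_j=\Phi(g_j^{-1}\,\cdot\,)$. Join $m$ copies of $Y$ by edges to a base point. Map the resulting polyhedron to $\HH$ by $g_jh$ on the $j$--th copy and by horizontal paths on the edges. Call this map $G$.

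Let $g$ be close to $o$. The image of the $j$--th copy of $Y$ misses $gB_i$ for $i\neq j$. So on this copy $\lk_g(G)$ is represented by a map into the $j$--th summand of $W$. This map has degree one on $S^n$ by Example \ref{ex}, and therefore is homotopic to $\rho$. Since $W$ is simply connected, $\lk_g(G)=\rho\vee\dots\vee\rho$. By (\ref{nat}), for each $c$ in the image there is a Lipschitz map $f=G\beta$ with $\lk_g(f)=c$ for almost all $g$ near $o$. This proves the last assertion.

Now let $c\ne0$. Let $\varphi_i$ be the dilation by $\varepsilon2^{-i}$ followed by the translation by $2^{-i}$ along the $x_1$--axis. For small $\varepsilon$ the images of $f(S^k)\cup\bigcup B_j$ under the maps $\varphi_i$ are pairwise disjoint. Join $\varphi_if$ to $o$ along the axis. This gives a based map with Lipschitz constant $O(2^{-i})$.

Fix disjoint cubes in $S^k$ with sides comparable to $2^{-i}$. For $I\subset\mathbb N$, put the $i$--th map on the $i$--th cube if $i\in I$, and send the rest of $S^k$ to $o$. The resulting map $f_I$ is Lipschitz. With respect to the gauges $\Phi_j\varphi_i^{-1}$, for almost all $g$ near $o$, the class $\lk_g(f_I)$ is $c$ if $i\in I$ and $0$ otherwise. So the classes $[f_I]$ are all different.
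\end{proof}

\section{The wedge $W$}

Put $A=\Omega P$ and let $m\ge2$. The next proposition rests on the classical description of the fibre of $W\to P^m$ (see \cite{Por}).

\begin{proposition}\label{fibre}
Let $A_0\to A$ be adjoint to $\rho$. If the image of $\pi_k(\Sigma A_0^{\wedge m})\to\pi_k(\Sigma A^{\wedge m})$ is nonzero, or contains an element of infinite order, then the same holds for the image of $(\rho\vee\dots\vee\rho)_*$.
\end{proposition}

\begin{proof}
For a connected pointed complex $X$ with reduced cone $CX$ put
$$F(X)=\bigcup_j X^{j-1}\times CX\times X^{m-j}.$$
The projection $CX\to\Sigma X$ gives a natural map $F(X)\to\Sigma X\vee\dots\vee\Sigma X$. There is also a natural map $c\colon F(X)\to\Sigma X^{\wedge m}$, which is the quotient map on the first piece and is constant on the others.

The map $c$ has a homotopy section. Indeed, $U=CX\times X\cup X\times CX$ is equivalent to $\Sigma X\wedge X$, and $U\times X^{m-2}\subset F(X)$. The subspace $X^{m-2}$ can be contracted in $F(X)$, one coordinate at a time. So the inclusion factors up to homotopy through $U\wedge(X^{m-2})_+$. The projection of the latter space to $\Sigma X^{\wedge m}$ has a homotopy section, because $U$ is a suspension. On homology this projection agrees with the map induced by $c$, since $H_*(U\times X^{m-2})$ maps onto $H_*(U\wedge(X^{m-2})_+)$. Whitehead's theorem gives the claim.

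The pair $(CA,A)$ is equivalent to the pair formed by the path and loop spaces of $P$. Hence $F(A)\to W$ is the homotopy fibre of $W\to P^m$. It is injective on homotopy groups, because $W\to P^m$ is surjective on them. Now lift a class from $\pi_k(\Sigma A_0^{\wedge m})$ to $\pi_k(F(A_0))$ and use the naturality of both maps.
\end{proof}

\begin{proposition}\label{bottom}
The map $S^{m(n-1)+1}\to\Sigma A^{\wedge m}$ induced by $S^{n-1}\to A$ has infinite order. If $q=n+2$, then its composition with the suspended Hopf map $\eta$ is essential.
\end{proposition}

\begin{proof}
The generator of $H^n(P;\Z)$ gives, via $\Sigma A\to P$, a class $\iota\in H^{n-1}(A;\Z)$. The suspension of $\iota^{\otimes m}$ restricts to a generator on the sphere, whence the first assertion. If $q=n+2$, then $P$ has no $(n+2)$--cells. So modulo 2 we have $\Sq^1\iota=\Sq^2\iota=0$, and $\Sq^2\iota^{\otimes m}=0$. Therefore the map does not extend over the mapping cone of $\eta$, where $\Sq^2\ne0$.
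\end{proof}

\begin{proposition}\label{stems}
Let $n\ge4$, $q=n+2$, $k\ge2n-1$ and $k\ne2n+1,\,2n+4,\,2n+8$. Then $\pi_k(\Sigma A^{\wedge m})\ne0$ for some $m\ge2$.
\end{proposition}

\begin{proof}
Let $j$ be the least nonnegative integer different from $2,5,9$ and congruent to $k-(2n-1)$ modulo $n-1$. Then $k=m(n-1)+1+j$ with $m\ge2$, and
\begin{equation}\label{minimal}
j\le n-2\qquad\text{or}\qquad j-(n-1)\in\{2,5,9\}.
\end{equation}
For $j=0,1$ apply Proposition \ref{bottom}.

Write $H$ for the spectrum $H\F$. Let $E$ be the Postnikov truncation of the sphere spectrum $\mathbb S$ retaining $\pi_0$ and $\pi_1$. It is a ring spectrum and fits in a cofibre sequence
\begin{equation}\label{cof}
\Sigma^{-1}H\Z\stackrel{\Sq^2}{\longrightarrow}\Sigma H\stackrel{\sigma}{\longrightarrow}E .
\end{equation}
We have $A\simeq\Omega^\infty\Sigma^{n-1}E$, and so there is a map $\Sigma^\infty A\to\Sigma^{n-1}E$. It suffices to show that the induced homomorphism
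\begin{equation}\label{goal}
\pi_{2n-1+j}(\Sigma A\wedge A)\to\pi_j(E\wedge E)
\end{equation}
is nonzero. Indeed, we may then smash with $m-2$ copies of $S^{n-1}\to A$, and the corresponding map $E\wedge E\to E^{\wedge m}$ has a left inverse. Recall that $\Sigma^\infty\Omega^\infty X\to X$ is $2c$--connected for a $(c-1)$--connected spectrum $X$.

\emph{The cases $j=3,4$.} Here $j\le n-2$ by (\ref{minimal}). The last remark and the Freudenthal theorem show that (\ref{goal}) is onto. Further, $\pi_j(E\wedge E)=\pi_j(E\wedge(E/\mathbb S))$. The lowest homotopy group of $E/\mathbb S$ is $\pi_3\cong\pi_2(\mathbb S)=\Z/2$. After localization at 3 it is $\pi_4\cong\pi_3(\mathbb S)_{(3)}=\Z/3$. Smashing with $E$ preserves the lowest group, so $\pi_j(E\wedge E)\ne0$ in both cases.

\emph{The cases $j\ge6$.} Put $i=j-2$, so that $i\ge4$ and $i\ne7$. By (\ref{minimal}) and the minimality of $j$, one of the following holds:
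\begin{equation}\label{three}
i<n;\qquad i=n+2\ \text{ with }n=4\text{ or }n\ge7;\qquad i=n+6\ \text{ with }n\ge8 .
\end{equation}
In particular, $i\le2n$. Let $\mathcal A$ be the mod 2 Steenrod algebra and $\chi$ its conjugation. Let $J\subset\mathcal A^i$ be spanned by the admissible monomials of excess greater than $n$. By \cite{Ser}, $J$ is the kernel of $\mathcal A^i\to H^{n+i}(K;\F)$, where $K=K(\F,n)$. We claim that
\begin{equation}\label{notin}
x_i=\Sq^2\Sq^{i-4}\Sq^2\notin J+\chi J .
\end{equation}
The Adem relations give the admissible forms
$$x_4=\Sq^3\Sq^1,\quad x_5=\Sq^5+\Sq^4\Sq^1,\quad x_6=\Sq^5\Sq^1,\quad x_8=\Sq^6\Sq^2,$$
$$x_i=\Sq^{i-3}\Sq^3+\tbinom{i-5}{2}\Sq^{i-2}\Sq^2,\qquad i\ge9 .$$
If $i<n$, then $J=0$ and (\ref{notin}) holds. If $(n,i)=(4,6)$, then $J+\chi J$ is spanned by $\Sq^6$ and $\chi\Sq^6=\Sq^4\Sq^2$, and (\ref{notin}) holds again.

In the remaining cases $J$ is spanned by $\Sq^{i-t}\Sq^t$, $0\le t\le t_0$, where either $t_0=0$ and $i\ge9$, or $t_0=2$ and $i\ge14$. So $x_i\notin J$. We use the dual algebra $\F[\xi_1,\xi_2,\dots]$ of \cite{Mil} and put $\zeta_r=\chi\xi_r$. The space $J$ is also spanned by the Milnor basis elements $\Sq(i-3t,t)$, $t\le t_0$. Hence $\chi J$ is spanned by the functionals that take the coefficient of $\zeta_1^{i-3t}\zeta_2^t$, $t\le t_0$. Since
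$$\xi_3=\zeta_1^7+\zeta_1^4\zeta_2+\zeta_1\zeta_2^2+\zeta_3,$$
their values on the elements $\xi_3\,\zeta_1^{i-7-3t}\zeta_2^t$, $t\le t_0$, form a unitriangular matrix. But a product of two squares vanishes on multiples of $\xi_3$. So an equality $x_i=u+\chi u'$ with $u,u'\in J$ forces $u'=0$ and $x_i\in J$. This proves (\ref{notin}).

Choose $w\in\pi_i(H\wedge H)=(\mathcal A^i)^*$ that vanishes on $J+\chi J$ and has $w(x_i)=1$. Since the interchange of factors acts as $\chi$, the class $w$ lifts both to $\pi_{2n+i}(K\wedge\Sigma^nH)$ and to $\pi_{2n+i}(\Sigma^nH\wedge K)$.

Let $\Gamma$ be the cofibre of $\Sigma^\infty K\to\Sigma^nH$. It is $2n$--connected. Thus $\Gamma\wedge\Gamma$ is $(4n+1)$--connected, and, as $i\le 2n$, the map
$$\pi_{2n+i}(K\wedge\Gamma)\to\pi_{2n+i}(\Sigma^nH\wedge\Gamma)$$
is injective. The first lift has zero image in the right hand group, because the second lift exists. So it has zero image in the left hand group, and $w$ comes from the stable group $\pi^s_{2n+i}(K\wedge K)$. By the Freudenthal theorem it comes from $\pi_{2n+1+i}(\Sigma K\wedge K)$. Composing with the map $K\to A$ induced by $\sigma$, we find $(\sigma\wedge\sigma)_*w$ in the image of (\ref{goal}).

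It remains to see that this element is nonzero. By (\ref{cof}), this means that $\sigma_*w\in H_{i+1}(E;\F)$ is not the image of an integral class under the operation dual to $\chi\Sq^2=\Sq^2$. Since $\Sq^2\Sq^2=\Sq^1\Sq^2\Sq^1$ vanishes on the fundamental class of $H\Z$, there is $\kappa\in H^3(E;\F)$ with $\sigma^*\kappa=\Sq^2$. Put $\omega=\Sq^2\Sq^{i-4}\kappa$. The same relation shows that $\Sq^2\omega$ is in the image of $\Sq^1$, and so it vanishes on integral homology classes. On the other hand, $\langle\omega,\sigma_*w\rangle=w(x_i)=1$.
\end{proof}

\section{Nonvanishing theorems}

It is known that $\pi_k^{\Lip}(\HH^n)=0$ for $k<n$ (see \cite{WY1}), and that $\pi_k^{\Lip}(\HH^1)=0$ for $k\ge2$ (see \cite{WY2}). Nontriviality was proved for $k=n$ by Balogh and F\"assler \cite{BF}, for $k=n+1$ by Haj{\l}asz \cite{Haj}, and for $k=2n-1$ with $n$ even by Haj{\l}asz, Schikorra and Tyson \cite{HST}. The argument closest to ours is that of \cite{Haj}. It relies on the smallness of the whole image of a null--homotopy, which is not available for large $k$. In Proposition \ref{thin} only a preimage has to be small.

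\begin{theorem}\label{main}
Let $n\ge2$. The group $\pi_k^{\Lip}(\HH^n)$ is uncountable in each of the following cases:
\begin{enumerate}
\item $k=m(n-1)+1$ or $k=m(n-1)+2$ with $m\ge1$;
\item $k\ge2n-1$ and $k\ne2n+1,\,2n+4,\,2n+8$.
\end{enumerate}
For $k=m(n-1)+1$ it has elements of infinite order.
\end{theorem}

\begin{proof}
In the first case apply Corollary \ref{real} with $A_0=S^{n-1}$. For $m=1$ its hypothesis holds because $\pi_k(S^n)=\pi_k(P)\ne0$ for $k=n,n+1$. For $m\ge2$ it holds by Propositions \ref{fibre} and \ref{bottom}. This also gives the last assertion.

For $n=2,3$ the second case is contained in the first. For $n\ge4$ the map $S^{n-1}\to A$ is an isomorphism on $\pi_i$ for $i\le n$, and $\pi_{n+1}(A)=0$. So $A$ is equivalent to a complex obtained from $S^{n-1}$ by attaching cells of dimension at least $n+2$, finitely many in each dimension. The nonzero class of Proposition \ref{stems} comes from $\Sigma A_0^{\wedge m}$ for a skeleton $A_0$ of this complex. Now use Proposition \ref{fibre} and Corollary \ref{real}.
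\end{proof}

\begin{corollary}
For $n=2,3$ the group $\pi_k^{\Lip}(\HH^n)$ is nontrivial iff $k\ge n$. For every $n\ge2$ it is nontrivial for all $k\ge2n+9$.
\end{corollary}

For H\"older maps, Gromov's argument \cite{Gro} gives $\pi_n^\gamma(\HH^n)\ne0$ when $\gamma>(n+1)/(n+2)$. Haj{\l}asz, Mirra and Schikorra \cite{HMS} proved that $\pi_{2n-1}^\gamma(\HH^n)\ne0$ for even $n$ and $\gamma>(2n+1)/(2n+2)$. The next theorem lowers the second exponent to the first one, removes the parity condition and adds infinitely many degrees.

\begin{theorem}\label{holder}
Let $n\ge2$, $m\ge1$ and $(n+1)/(n+2)<\gamma<1$. Then $\pi^\gamma_{m(n-1)+1}(\HH^n)$ is uncountable and has elements of infinite order. In particular, $\pi_k^\gamma(\HH^2)\ne0$ for all $k\ge2$ and $3/4<\gamma<1$.
\end{theorem}

\begin{proof}
Apply Corollary \ref{real} with $q=n+1$ and $A_0=S^{n-1}$. For $m\ge2$ use Proposition \ref{fibre} and the first assertion of Proposition \ref{bottom}.
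\end{proof}

\subsection{Embedded Legendre spheres}

In \cite{DHLT} it was asked whether an essential map $S^k\to S^n$ remains Lipschitz essential when $S^n$ is embedded in $\HH^n$ as a Legendre sphere. Wenger and Young \cite{WY2} showed that it does not if $n+2\le k\le2n-2$. For $n=2$ the answer is positive in all degrees.

\begin{theorem}
A smooth Legendre embedding $f\colon S^2\to\HH^2$ induces an injection $\pi_k(S^2)\to\pi_k^\gamma(\HH^2)$ for all $k$ and all $3/4<\gamma\le1$.
\end{theorem}

\begin{proof}
A Lipschitz homotopy is H\"older, so we may take $\gamma<1$ and $P=K(\Z,2)$. On the Legendre plane $\{x=0,\ z=0\}$ we have $\Phi^0=(y,-1)$. Hence $\Phi/|\Phi|$ has degree $\pm1$ on the one--point compactification of this plane. By the Darboux theorem for Legendre submanifolds and a dilation, $\Phi$ can be transplanted to a small neighborhood of any point of $f(S^2)$, the plane going to $f(S^2)$. Do this at two points other than the base point, and correct the signs by reflections of $\R^3$ fixing $e$. Then for almost all $g$ near $o$ the class $\lk_g(f)$ is that of the pinch map
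$$\phi\colon S^2\to S^2\vee S^2\subset P\vee P .$$

By (\ref{nat}) it suffices to show that $\phi_*$ is injective. This is clear on $\pi_2$. For $k\ge3$ every element of $\pi_k(S^2)$ is $\eta\beta$ with $\beta\in\pi_k(S^3)$. Since $\eta$ has Hopf invariant one and $\pi_3(P)=0$, the map $\phi\eta$ is, up to sign, the Whitehead product of the two inclusions of $S^2$. This is the inclusion of the fibre $F(S^1)=S^3$ of $P\vee P\to P\times P$, which is injective on homotopy groups.
\end{proof}

\section{Generalisations}

The linking class is local in the target, and it is stable for maps that miss the spheres $gL_j$. The first two remarks below use this. The third marks the limit of the method.
\begin{itemize}
\item Theorems \ref{main} and \ref{holder} hold for every contact manifold of dimension $2n+1\ge5$ with a Carnot--Carath\'eodory distance. A Darboux chart is locally bi--Lipschitz, and a dilation puts our maps and the supports of our gauges inside it. The maps $\Phi_j(g^{-1}\,\cdot\,)$ are extended by $e$, and Proposition \ref{thin} is a local statement.

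\item Let $k$ be as in the first case of Theorem \ref{main}, let $f=G\beta$ be the corresponding map from the proof of Corollary \ref{real}, and let $k<p<k+1$. Then $u(x)=f(x/|x|)$ has finite $p$--energy on the unit ball of $\R^{k+1}$, but it is not an almost everywhere limit of Lipschitz maps $u_i$ into $\HH^n$ of bounded $p$--energy. Otherwise, by Fatou's lemma and Morrey's inequality, a subsequence would converge to $f$ uniformly on some concentric sphere. Here $G$ is defined on an $n$--dimensional polyhedron, so $f$ misses $\bigcup gL_j$ for an open dense set of $g$. Hence for large $i$ the restriction of $u_i$ to that sphere has nonzero linking class on a set of $g$ of positive measure. But it extends to the ball, a contradiction. For $n=2,3$ this covers every noninteger $p>n$. Earlier results on the lack of density of Lipschitz maps are in \cite{DHLT,HST}.

\item For $n+2\le k\le2n-2$ one has $\pi_k(W)=0$, so the linking class gives no information. These degrees, and those of $2n+1$, $2n+4$, $2n+8$ that are not covered by the first case of Theorem \ref{main}, remain open. They occur only for $n\ge4$.
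\end{itemize}

\end{document}
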